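# A topological characterization of the Grassmannians Gr(n,2n) and the spinor varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Fano manifold homeomorphic to the Grassmannian $Gr(n,2n)$, to a spinor variety, or to an exceptional Hermitian symmetric space is biholomorphic to it. In odd dimension the same holds for every compact Kähler manifold. This extends the theorems of Hirzebruch–Kodaira and Brieskorn to two more infinite series. No group action, special metric or projective embedding is assumed. For Lagrangian Grassmannians we obtain the conclusion when the manifold is covered by lines.

## 1. Introduction

### 1.1. Main result

A basic problem about irreducible Hermitian symmetric spaces of compact type (IHSS) is to recognize them from as little information as possible. Hwang and Mok proved that they are rigid under Kähler deformation [HM98]. Mok recognized them by their varieties of minimal rational tangents (VMRT) [Mo08]. Liu [Li23] characterized those of tube type, namely
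$$\mathbb Q^n,\quad Gr(n,2n),\quad Lag(n,2n),\quad \mathbb S_{2n},\quad E_7/P_7,$$
as the Fano manifolds of Picard number one on which two general points are joined by a $\mathbb C^*$-action of Euler type at both ends.

All these results start from holomorphic data. The oldest characterizations need only the topology.

**Theorem 1.1** ([HK57], [Ya77], [Br64]). *Let $X$ be a compact Kähler manifold.*

1. *If $X$ is homeomorphic to $\mathbb P^N$, then $X\cong\mathbb P^N$.*
2. *If $X$ is homeomorphic to $\mathbb Q^N$ with $N\ge3$, then $X\cong \mathbb Q^N$, unless $N$ is even and $K_X$ is ample.*

Here Novikov's theorem is used to pass from diffeomorphisms to homeomorphisms. Kotschick and Thung [KT19] proved Kähler rigidity for a five-dimensional $G_2$-variety.

Theorem 1.1 is proved by computing the Fano index, which is large enough to identify $X$. This is not possible for the other series in Liu's list, where the index grows like the square root of the dimension. Our main result is the following. A *line* is a rational curve of degree one for the ample generator of the Picard group.

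**Theorem 1.2.**

1. *Let $S$ be one of $Gr(n,2n)$ $(n\ge3)$, $\mathbb S_n$ $(n\ge5)$, $E_6/P_1$, $E_7/P_7$. A compact Kähler manifold $X$ homeomorphic to $S$ is biholomorphic to $S$, unless $\dim S$ is even and $K_X$ is ample.*
2. *A projective manifold which is homeomorphic to $Lag(n,2n)$ $(n\geq3)$ and covered by lines is biholomorphic to $Lag(n,2n)$.*

The omitted values of $n$ give projective spaces and quadrics. Thus $S$ in (1) carries a unique Fano structure up to isomorphism, which contains the theorem of [HM98] for these spaces. It carries a unique Kähler complex structure if it is $Gr(n,2n)$ with $n$ odd, $\mathbb S_n$ with $n\equiv2,3\pmod 4$, or $E_7/P_7$.

We do not exclude the alternative that $K_X$ is ample, which is also present in Brieskorn's theorem. We do not remove the assumption on lines in (2), and we do not treat $Gr(a,a+b)$ with $a\ne b$.

### 1.2. Outline of the proof

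In [Li23], the $\mathbb C^*$-actions produce prolongations of the VMRT, and the classification of Fu and Hwang then identifies it. We extract prolongations from the topology instead. They appear one level lower, on the VMRT of the space of lines through a point.

Riemann–Roch gives $h^0(T_X)\ge\dim\operatorname{Aut}(S)$. The degrees of the relations in the cohomology ring, together with quantum cohomology, show that $X$ is covered by lines. Fix an irreducible covering family of lines. Let $H_x$ be the space of its members through a general point $x$, polarized by the class $u$ of the tangent map. The first Pontryagin class shows that the components of $H_x$ are Fano manifolds of large index. Two general results then control $H_x$.

**Theorem 1.3.** *Let $X$ be a Fano manifold with $\operatorname{Pic}X=\mathbb ZL$ which is covered by lines. If $\operatorname{ch}_2(T_X)$ is a positive multiple of $L^2$, then $H_x$ is irreducible.*

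**Theorem 1.4.** *Let $X$ be a Fano manifold of Picard number one which is covered by lines. Assume that for general $x$ the variety $H_x$ is irreducible, $\operatorname{Pic}H_x=\mathbb Zu$, and no nonzero vector field on $H_x$ vanishes to order at least two at a general point. Then*
$$h^0(T_X)\le\dim X+h^0(T_{H_x})+2 .$$

In our situation this upper bound contradicts the Riemann–Roch lower bound. So, when $H_x$ has Picard number one, its VMRT has a nonzero prolongation. The Fu–Hwang classification and two applications of Mok's theorem finish the proof.

Section 2 constructs the lines and proves Theorem 1.3. Section 3 proves Theorem 1.4 and studies the prolongations. Section 4 proves Theorem 1.2.

### Notations

We work over $\mathbb C$. The degree of a cohomology class is half its real degree. For $Y\subset\mathbb PV$, we write $\hat Y$ for the affine cone, $\hat T_v$ for its tangent space at $v$, and $\mathfrak{aut}(\hat Y)\subset\mathfrak{gl}(V)$ for its Lie algebra of linear automorphisms. The *prolongation* $\mathfrak{aut}(\hat Y)^{(1)}$ consists of the maps $A:\operatorname{Sym}^2V\to V$ with $A(v,\cdot)\in\mathfrak{aut}(\hat Y)$ for all $v$.

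Let $h$ be the ample generator on $S$. Write $N=\dim S$, $c_1(S)=ih$ and $\operatorname{ch}_2(T_S)=\frac\delta2h^2$, and put
$$p=i-2,\qquad r=(p+\delta)/2 .$$

| $S$ | $N$ | $i$ | $\delta$ | $r$ | $\dim\operatorname{Aut}S$ | VMRT |
|---|---|---|---|---|---|---|
| $Gr(n,2n)$ | $n^2$ | $2n$ | $2$ | $n$ | $4n^2-1$ | $\mathbb P^{n-1}\times\mathbb P^{n-1}$ |
| $\mathbb S_n$ | $n(n-1)/2$ | $2n-2$ | $4$ | $n$ | $n(2n-1)$ | $Gr(2,n)$ |
| $E_6/P_1$ | $16$ | $12$ | $6$ | $8$ | $78$ | $\mathbb S_5$ |
| $E_7/P_7$ | $27$ | $18$ | $8$ | $12$ | $133$ | $E_6/P_1$ |
| $Lag(n,2n)$ | $n(n+1)/2$ | $n+1$ | $1$ | $n/2$ | $n(2n+1)$ | $v_2(\mathbb P^{n-1})$ |

In the classical cases, $\delta$ is computed from the tautological bundles. In the exceptional cases $b_4(S)=1$, and $\delta$ follows from Lemma 2.4 applied to $S$.

## 2. From topology to lines

### 2.1. Characteristic classes

**Proposition 2.1.** *Let $X$ be a compact Kähler manifold homeomorphic to a space $S$ in the table. Then $X$ is projective and $\operatorname{Pic}X=\mathbb ZL$ with $L$ ample. Either $N$ is even and $K_X$ is ample, or*
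$$-K_X=iL,\qquad \operatorname{ch}_2(T_X)=\tfrac\delta2L^2,\qquad h^0(T_X)\ge\dim\operatorname{Aut}S .$$

*Proof.* The first assertion follows from $H^1(X,\mathbb Z)=0$, $H^2(X,\mathbb Z)=\mathbb Z$ and Kodaira's embedding theorem. After composing with complex conjugation on $S$ if necessary, the homeomorphism identifies $h$ with $L$. It then preserves orientation. It also preserves $w_2$ and, by Novikov's theorem, the rational Pontryagin classes. Hence it preserves $\hat A$ and $\operatorname{ch}(T\oplus T^*)$, and $c_1(X)=(i+2t)L$ for an integer $t$.

As in [HK57], Riemann–Roch gives $\chi(\mathcal O_X)=\chi(S,\mathcal O(t))$. The left side is positive, because the odd Betti numbers vanish. The right side is zero for $-i<t<0$, and has sign $(-1)^N$ for $t\le-i$. So either $K_X$ is ample and $N$ is even, or $t\ge0$. In the second case $X$ is Fano, so $\chi(\mathcal O_X)=1$ and $t=0$.

The Todd classes of $X$ and $S$ now agree, and therefore
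$$\chi(T_X)+\chi(\Omega_X)=\chi(T_S)+\chi(\Omega_S)=\dim\operatorname{Aut}S-1 .$$
Since $h^{1,q}(X)=0$ for even $q$, we have $\chi(\Omega_X)\le-1$. Nakano vanishing gives $H^q(T_X)=0$ for $q\ge2$. Thus $h^0(T_X)\ge\chi(T_X)\ge\dim\operatorname{Aut}S$. ∎

Twisting an index by the complexified tangent bundle, so that only Pontryagin classes enter, is a device also used in [GMS11].

### 2.2. Existence of lines

The next statement rests on the positivity of point descendants. For such positivity see [Wu26], and see [OAI26] for a related use of Gromov–Witten invariants on Fano manifolds. We claim no novelty for it, but include a proof of the form we need.

**Proposition 2.2.** *Let $X$ be a Fano manifold of dimension $N$ with $\operatorname{Pic}X=\mathbb ZL$ and $-K_X=iL$, where $i\ge2$. Then small quantum multiplication by $L$ at $q=1$ is not nilpotent.*

*Proof.* Put $a_d=\langle\tau_{di-2}(\mathrm{pt})\rangle_{0,1,d}$, and embed $X$ in a projective space by $bL$ for some $b>0$. We first show that $a_d\ge0$, and that
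$$a_d\ge(bd)^{-di}\quad\text{if there is a free map }\mathbb P^1\to X\text{ of degree }d.\tag{2.1}$$

Choose $x=[1:0:\dots:0]\in X$ very general, so that every rational curve through $x$ is free. In the graph space $\overline M_{0,0}(X\times\mathbb P^1,(d,1))$, let $\Gamma$ be the locus of maps which have no vertical component over $\infty$ and send $\infty$ to $x$. Givental's map to quasi-maps [Gi96] restricts to a proper $\mathbb C^*$-equivariant morphism $\mu:\Gamma\to\mathbb A$. Here $\mathbb A$ is the affine space of tuples of polynomials $(f_0,f_1,\dots)$ with $f_0$ monic of degree $bd$ and the others of smaller degree. Its weights lie between $1$ and $bd$.

The fixed locus of $\Gamma$ is the fibre of $\overline M_{0,1}(X,d)$ over $x$. Its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. By virtual localization [GP99], the equivariant multiplicity of $\mu_*[\Gamma]^{\rm vir}$ at the fixed point of $\mathbb A$ is $a_d\hbar^{-di}$.

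By freeness, the maps $\mathbb P^1\to X$ of degree $d'$ sending $\infty$ to $x$ form a smooth scheme of pure dimension $d'i$. The map $\mu$ remembers only the main component and the positions and degrees of the bubble trees. So the locus where the main component has degree $d'<d$ has image of dimension at most $d'i+(d-d')<di$. It follows that $\mu_*[\Gamma]^{\rm vir}$ is the class of the closure of the space of honest maps of degree $d$. This effective cycle degenerates equivariantly to a sum of coordinate subspaces, each of multiplicity at least $(bd)^{-di}\hbar^{-di}$. This proves (2.1), which applies to infinitely many $d$.

The fundamental solution of the quantum differential equation [Gi96] contains the entire solution
$$s(q)=\mathrm{pt}+\sum_{d\geq1,\,a}q^d\Big\langle\phi_a,\frac{\mathrm{pt}}{1-\psi}\Big\rangle_{0,2,d}\phi^a
\qquad\text{of}\qquad q\frac{ds}{dq}=L*_qs ,$$
where $\phi_a,\phi^a$ are dual bases. By the string equation, $\int_Xs=1+\sum a_dq^d=:G(q)$. Let $\nu$ be the degree operator and $P=L*_1$. By homogeneity, $y(t)=t^\nu s(t^i)$ satisfies
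$$y'=(iP+\nu/t)\,y .$$

If $P$ is nilpotent, its operator norm can be made arbitrarily small by a choice of norm. Gronwall's inequality then gives $G(t^i)=O(e^{\varepsilon t})$ as $t\to+\infty$, for every $\varepsilon>0$. But (2.1) gives $G(t^i)\ge3^{di}=3^{it/3b}$ at $t=3bd$, for infinitely many $d$. This is a contradiction. ∎

**Corollary 2.3.** *A Fano manifold $X$ homeomorphic to a space $S$ in Theorem 1.2(1) is covered by lines.*

*Proof.* The Coxeter number of $\operatorname{Aut}^0S$ equals $i$. So in Borel's presentation, $H^*(X,\mathbb Q)$ has generators of degree less than $i$ and relations of degree at most $i$. If $\deg\alpha+\deg\beta\le i$, then
$$\alpha*\beta=\alpha\cup\beta+\langle\alpha,\beta,\mathrm{pt}\rangle_{0,3,1}\,q .$$
If no line passes through a general point, the last term vanishes. The generators then satisfy all the classical relations in the quantum ring, so $L$ is nilpotent there. This contradicts Proposition 2.2. ∎

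For $Lag(n,2n)$ the relations reach degree $2n>i$. This is the reason for the extra assumption in Theorem 1.2(2).

### 2.3. The lines through a general point

In this subsection $X$ is any Fano manifold of dimension $N$ which is covered by lines, with $\operatorname{Pic}X=\mathbb ZL$ and $-K_X=iL$. Let $M$ be the moduli scheme of stable maps of degree one. Let $\mathcal K$ be the normalization of a reduced component of $M$ whose lines cover $X$. It is projective. Write $\pi:U\to\mathcal K$ for the universal $\mathbb P^1$-bundle and $e:U\to X$ for the evaluation map, and put $u=K_{U/\mathcal K}$.

For general $x$, all lines through $x$ are free, and $H_x=e^{-1}(x)$ is smooth of pure dimension $p=i-2$. The tangent map $\tau:H_x\to\mathbb PT_xX$ is finite and birational onto the VMRT $\mathcal C_x$, and $\tau^*\mathcal O(1)=u|_{H_x}$ ([Ke02], [HM04]). A general line is immersed, with normal bundle $\mathcal O(1)^p\oplus\mathcal O^{N-1-p}$.

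**Lemma 2.4.** *Suppose that $\operatorname{ch}_2(T_X)=\frac\delta2L^2$, and put $r=(p+\delta)/2$. There are a line bundle $A\equiv ru+\delta L$ on $U$ and an effective Weil divisor $D$, supported over the non-free lines, such that*
$$K_{U/X}\sim-A-D .$$
*In particular $-K_{H_x}\equiv ru$.*

The last formula is known; see [AC12, Proposition 1.3].

*Proof.* Let $\mathbb E$ be the dual of $R\pi_*[T_\pi\to e^*T_X]$, the usual obstruction theory. It is a perfect complex in degrees $-1,0$, and its cokernel is the pull-back of $\Omega_M$.

Put $\theta=\pi_*(L^2)$, so that $u=\theta-2L$. Grothendieck–Riemann–Roch gives
$$-c_1(\mathbb E)\equiv\pi_*\big(\operatorname{ch}_2(T_X)+\tfrac i2L(2L-\theta)\big)=(r+1)\theta .$$
Hence $A:=-\det\mathbb E-u+K_X$ is numerically $ru+\delta L$.

At a codimension one point of $\mathcal K$, let $t$ be the length of the torsion of the pull-back of $\Omega_M$, and let $t'$ be the length of $\Omega_{\mathcal K/M}$. The coefficient of $\det\mathbb E-K_{\mathcal K}$ at this point is $t-t'$.

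We use the following consequence of the Lipman–Sathaye theorem [LS81]. For a variety with a Noether normalization, the Jacobian ideal is contained in that of its normalization at each codimension one point of the latter. Applied to our component of $M$, this gives $t\ge t'$. Both lengths vanish at free lines. ∎

Let $U\to X'\xrightarrow{\rho}X$ be the Stein factorization, and let $R\subset X'$ be the locus where $\rho$ is not étale. Each line of $\mathcal K$ has a canonical lift to $X'$.

**Lemma 2.5.** *The canonical lift of a free line avoids $R$. If $\deg\rho>1$, then every line meets $\rho(R)$. In particular, $H_x$ cannot have exactly two components.*

*Proof.* The map $e$ is smooth along a free line. Its local sections give local sections of $\rho$, and $X'$ is normal. This proves the first assertion. If $\deg\rho>1$, then $\rho(R)$ is an ample divisor, by purity and because $X$ is simply connected. Finally, a double cover would have $R=\rho^{-1}(\rho(R))$, which contradicts the first two assertions. ∎

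*Proof of Theorem 1.3.* Suppose that $\deg\rho>1$. We construct a fibration over a curve whose relative anticanonical class is too positive. The principle that such fibrations cannot exist goes back to [KMM92].

*Step 1: a fibration of $X'$.* The inclusion of the étale locus of a map from a normal variety to a smooth one is an affine morphism [St]. So the preimage of $R$ in $U$ has pure codimension one. By Lemma 2.5 it does not dominate $\mathcal K$. It is therefore a union of fibres of $\pi$. Thus a canonical lift which meets $R$ lies in $R$.

Take the quotient of $X'$ by chains of canonical lifts [Ko96, IV.4.16]. This is a proper morphism $\varphi:X'_0\to Z$ on a dense open subset, whose fibres are the equivalence classes. Since $R$ is a union of classes, we may shrink $Z$ so that $X'_0\cap R=\emptyset$ and $\varphi$ is smooth. Its fibres $F$ are smooth, projective and of positive dimension.

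*Step 2: lines transverse to a fibre.* A point of $U\times_XF$ is a marked line together with a point $y\in F$ above the marked point. Say that it *follows* $F$ if the map $\mathbb P^1\to X$ lifts to $F$ with the marked point going to $y$.

This condition is closed, since curves of degree one in $F$ form a proper family. It is also open. Indeed, nearby lines lift to $X'_0$ because $\rho$ is étale there, and $\varphi$ maps these lifts into a small ball, hence to a point.

Take a general $x$ and a line $\ell$ through it. Suppose that $\ell$ followed the fibre through $y$ for every $y\in\rho^{-1}(x)$. We would obtain $\deg\rho$ disjoint lifts of $\ell$ in the étale locus. Then $\ell$ would avoid $\rho(R)$, contrary to Lemma 2.5. So, for a general fibre $F$, some connected component of $U\times_XF$ has no point which follows $F$.

Restrict this component to a general complete intersection curve $T\subset F$, and take a connected component $g:P\to T$ of the result. By Bertini's theorem, $P$ is normal of dimension $p+1$ and $g$ is generically smooth. By adjunction and Lemma 2.4,
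$$\omega_P\otimes A\cong g^*\omega_T(-D_P),\tag{2.2}$$
where $D_P$ is effective and supported in fibres of $g$.

*Step 3: $u$ is nef on $P$.* Let $\gamma\to P$ be the normalization of a curve. Let $\Sigma\to\gamma$ be the corresponding family of lines, with marked section $\sigma$. The conormal bundle of $\sigma$ is $u|_\gamma$.

On $\sigma$, the map $\Sigma\to X$ has a given lift to $F$. This extends to a lift into $X'_0$ on a connected analytic neighbourhood of $\sigma$. Compose it with $\varphi$ and with local coordinates on $Z$ centred at $\varphi(F)$. We obtain holomorphic functions vanishing on $\sigma$.

Suppose that they all vanish identically. Then a disc around the marked point of each line of $\Sigma$ lifts to $F$. The component of $\mathbb P^1\times_XF$ containing this disc is finite étale over $\mathbb P^1$, so the line follows $F$. This is excluded.

Hence one of the functions vanishes to a finite order $k\ge1$ along $\sigma$. Its leading term is a nonzero section of $u^k|_\gamma$, so $u\cdot\gamma\ge0$.

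*Step 4: vanishing.* The class $u$ is nef on $P$ and ample on the general fibre of $g$. The class $L$ is pulled back from an ample class on $T$. Since $\delta>0$, the bundle $A\equiv ru+\delta L$ is nef and big.

Let $\tilde g:\tilde P\to T$ be obtained by resolving the singularities of $P$, and put $\mathcal G=\tilde g_*(\omega_{\tilde P}\otimes A)$. By (2.2), $\mathcal G$ is a subsheaf of full rank in $\omega_T\otimes g_*\mathcal O_P$. The trace gives a nonzero map $\mathcal G\to\omega_T$, so $H^1(T,\mathcal G)\ne0$ by Serre duality. But this group injects into $H^1(\tilde P,\omega_{\tilde P}\otimes A)$, which vanishes by the Kawamata–Viehweg theorem. This contradiction shows that $\deg\rho=1$. ∎

Assume now that $H_x$ is irreducible, and let $W_x\subset T_xX$ be the span of $\hat{\mathcal C}_x$. We recall three facts of Hwang and Mok ([HM98], [Hw01, §2]).

- **(F1)** No proper foliation contains $W$. Hence the iterated brackets of $W$ generate $T_X$ at a general point.
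- **(F2)** The bracket $\Lambda^2W_x\to T_xX/W_x$ vanishes on the tangent lines of $\mathcal C_x$, that is, on $\alpha\wedge\hat T_\alpha$. So if these span $\Lambda^2W_x$, then $W_x=T_xX$.
- **(F3)** If $Y\subset\mathbb PV'$ is irreducible, smooth and nondegenerate, and $2(\dim Y+1)>\dim V'$, then its tangent lines span $\Lambda^2V'$.

We also use **Mok's theorem** [Mo08]: a Fano manifold of Picard number one whose VMRT at a general point is projectively equivalent to that of an IHSS is isomorphic to that IHSS.

**Lemma 2.6** (cf. [HM02]). *Let $S'$ be a rational homogeneous space associated to a long simple root, with VMRT $H'$. Suppose that $(H_x,u)\cong(H',\mathcal O(1))$ for general $x$. Then $N\le\dim S'$. If $S'$ is an IHSS of dimension $N$, then $X\cong S'$.*

*Proof.* Let $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$ be the graded nilradical of the parabolic, and let $\alpha$ be the marked root. The space $\mathfrak n_1=H^0(H',\mathcal O(1))^*$ surjects onto $W_x$.

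By Kostant's theorem [Kos61], $H_2(\mathfrak n)$ is generated as a Levi module by the vectors $e_\alpha\wedge e_{\alpha+\beta}$, with $\beta$ a simple root adjacent to $\alpha$. Here we use that $\alpha$ is long. So $\mathfrak n$ is the free Lie algebra on $\mathfrak n_1$ modulo the tangent lines of $H'$.

By (F2), $\mathfrak n$ surjects onto the symbol algebra of $W$ at $x$. By (F1), this algebra has dimension $N$. If $S'$ is an IHSS of dimension $N$, then $\mathfrak n_1\cong W_x=T_xX$, and Mok's theorem applies. ∎

## 3. Prolongations of the second VMRT

### 3.1. Vector fields on the space of lines

*Proof of Theorem 1.4.* Put $\mathfrak g=H^0(T_X)$. The subalgebra $\mathfrak g_x$ of fields vanishing at $x$ acts on $H_x$. An element which acts trivially on $H_x$ has every vector of $\hat{\mathcal C}_x$ as an eigenvector, so it acts on $W_x$ by a scalar. Let $\mathfrak k_x$ be the space of such elements whose scalar is zero. Then
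$$\dim\mathfrak g\le N+h^0(T_{H_x})+1+\dim\mathfrak k_x ,$$
and it suffices to show that $\dim\mathfrak k_x\le1$.

A field $\xi\in\mathfrak k_x$ is tangent to every line of $H_x$, with a double zero at $x$. Its second-order coefficient defines a linear map
$$\lambda:\mathfrak k_x\to H^0(H_x,u).$$
Over a dense open subset of $X$, the spaces $\mathfrak k_x$ and $\ker\lambda$ form subbundles of the trivial bundle with fibre $\mathfrak g$.

*Step 1: differentiating sections.* Let $\xi(x)$ be a local section of $\mathfrak k$. For $w\in W_x$, let $\xi'_w\in\mathfrak g$ be its derivative in the direction $w$. The field $\xi(x)$ vanishes at $x$, and its linear part kills $w$. Hence $\xi'_w\in\mathfrak g_x$. It induces a vector field $\eta_w$ on $H_x$, depending linearly on $w$.

Let $z\in H_x$ be general, with line $\ell$. Choose an affine coordinate $s$ on $\ell$ centred at $x$, and put $\alpha=\partial_s\in\hat{\mathcal C}_x$. We claim that
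$$\eta_\alpha\text{ vanishes at }z\text{ with linear part }\pm\lambda(\xi(x))(\alpha)\cdot\mathrm{Id},\tag{3.1}$$
with a fixed sign.

Write the positive part of the normal bundle of $\ell$ as $E\otimes\mathcal O(1)$, with $E$ a vector space. The stabilizer $\mathfrak g_\ell$ of $\ell$ acts on this bundle, covering its action on $\ell$. Subtracting the standard action of $\mathfrak{sl}_2$ on $\mathcal O(1)$ gives a linear map $\kappa:\mathfrak g_\ell\to\operatorname{End}E$.

The tangent space to $H_{\ell(t)}$ at $(\ell,t)$ is $E\otimes H^0(\mathcal O(1)(-t))$. Suppose that $\zeta\in\mathfrak g_\ell$ vanishes at $\ell(t)$. Up to sign conventions, its linear part on this space is $\kappa(\zeta)$ plus the scalar $\pm\frac12(\zeta|_\ell)'(t)$.

The fields $\xi(\ell(t))$ lie in $\mathfrak g_\ell$, act trivially on $H_{\ell(t)}$, and restrict on $\ell$ to $a(t)(s-t)^2\partial_s$. Thus $\kappa(\xi(\ell(t)))=0$. Differentiating at $t=0$ gives
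$$\xi'_\alpha\in\mathfrak g_\ell,\qquad \kappa(\xi'_\alpha)=0,\qquad \xi'_\alpha|_\ell=(a'(0)s^2-2a(0)s)\partial_s .$$
Since $a(0)=\lambda(\xi(x))(\alpha)$, this proves (3.1).

*Step 2: the image of $\lambda$ has dimension at most one.* Suppose that $\lambda(\xi)\ne0$. By (3.1), the field $\mathcal E_z=\pm\eta_\alpha/\lambda(\xi)(\alpha)$ vanishes at $z$ with linear part the identity. By hypothesis there is at most one such field, so $\mathcal E_z$ does not depend on $\xi$.

The rational map $z\mapsto\mathcal E_z\in H^0(T_{H_x})$ is nonconstant, so it has a nonzero polar divisor. Since $\eta_\alpha$ is linear in $\alpha$, this divisor is contained in the zero divisor of $\lambda(\xi)$. The latter is prime, because $u$ generates $\operatorname{Pic}H_x$. So all nonzero sections $\lambda(\xi)$ have the same divisor.

*Step 3: $\lambda$ is injective.* Let $\xi(x)$ be a local section of $\ker\lambda$, and let $\alpha$ be general. By (3.1), $\eta_\alpha$ vanishes to order at least two at $z$, so $\eta_\alpha=0$. Also $a(t)\equiv0$, so $\xi'_\alpha|_\ell=0$. Hence $\xi'_\alpha\in\mathfrak k_x$ and $\lambda(\xi'_\alpha)(\alpha)=0$.

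By Step 2, a nonzero section in the image of $\lambda$ does not vanish at a general $\alpha$. Therefore $\xi'_\alpha\in\ker\lambda$.

So $\ker\lambda$ is stable under differentiation along $W$. By (F1), it is stable under differentiation in every direction. It is thus a constant subspace of $\mathfrak g$. Its elements vanish at every general point, so it is zero. ∎

### 3.2. Existence of prolongations

For the rest of this section, $X$ is a Fano manifold homeomorphic to a space $S$ in Theorem 1.2(1). By Section 2, $H=H_x$ is an irreducible Fano manifold with $-K_H=ru$ and $r\ge p/2+1$. **We assume that $H$ has Picard number one.**

Since $2r>p+1$, the class $u$ generates $\operatorname{Pic}H$, and minimal rational curves on $H$ are lines. Choose a covering family of them. Let $Y\subset\mathbb PV$ be its VMRT at a general point $z$, where $V=T_zH$.

The map $\tau$ is an embedding near $z$ and sends these lines isomorphically to lines in $\mathbb PT_xX$. So the lines through $z$ are determined by their tangent directions, and their normal bundles have summands of degree $0$ or $1$. The tangent map of $H$ at $z$ is therefore an embedding. Thus $Y$ is smooth of pure dimension $m=r-2$, and $\dim V=p$. In the four cases,
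$$(m,p)=(n-2,\,2n-2),\quad(n-2,\,2n-4),\quad(6,10),\quad(10,16).\tag{3.2}$$

**Lemma 3.1.** *The cone $\hat Y$ spans $V$. If $Y$ is reducible, then $S=Gr(n,2n)$ and $\mathfrak{aut}(\hat Y)^{(1)}=0$.*

*Proof.* We have $p\le2m+2$. If $Y$ is irreducible, the first assertion follows from (F3) and (F2) applied to $H$.

Otherwise the components $Y_j$ are disjoint, which forces $p=2m+2$. The join of any two is $\mathbb PV$. Let $V_j$ be the span of $\hat Y_j$. For $j\ne k$ and general $v\in\hat Y_j$, $v'\in\hat Y_k$, Terracini's lemma gives $V=\hat T_v\oplus\hat T_{v'}$.

A prolongation $A$ satisfies $A(v,v')\in\hat T_v\cap\hat T_{v'}=0$. Hence $A(V_j,V_k)=0$. By Lemma 2.5 there are at least three components, and $V=V_k+V_l$ for any two distinct ones. So $A=0$. ∎

**Lemma 3.2.** *We have $\dim\mathfrak{aut}(\hat Y)\le p(m+1)$. If $Y$ is irreducible of codimension $c$ with $1\le c\le m$, then*
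$$\dim\mathfrak{aut}(\hat Y)\le(c+1)(m+1)+\tfrac12(m-c)(m-c+1).$$

*Proof.* For the first bound, choose a basis of $V$ in $\hat Y$, and use $\xi v\in\hat T_v$.

For the second, take general points $v_1,v_2,\ldots\in\hat Y$. Let $\mathfrak a_j\subset\mathfrak{aut}(\hat Y)$ be the subspace killing $v_1,\dots,v_j$, and put $I_j=\bigcap_{k\le j}\hat T_{v_k}$. Then $\mathfrak a_{c+1}$ has codimension at most $(c+1)(m+1)$.

A smooth nonlinear variety is not a cone. So the spaces $I_j$ decrease strictly until they vanish, and $\dim I_j\le\max(0,m+2-j)$.

Let $j\ge c+1$, $\xi\in\mathfrak a_j$ and $k\le j$. Then $\xi$ preserves $\hat T_{v_k}$, and this space together with the other $j-1$ points spans $V$. Hence $\operatorname{Im}\xi\subset I_j$. It follows that $\xi\mapsto\xi v_{j+1}$ embeds $\mathfrak a_j/\mathfrak a_{j+1}$ in $I_{j+1}$. Summing over $j\ge c+1$ gives the bound. ∎

**Proposition 3.3.** *For general $x$, the variety $Y$ is irreducible and $\mathfrak{aut}(\hat Y)^{(1)}\ne0$.*

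*Proof.* The leading term of a vector field on $H$ vanishing to order $k+1\ge2$ at $z$ lies in the $k$-th prolongation of $\mathfrak{aut}(\hat Y)$ [HM05, §1.2]. Its existence therefore implies $\mathfrak{aut}(\hat Y)^{(1)}\ne0$, and Lemma 3.1 then gives irreducibility.

The existence of such a field at a general point is a constructible condition on $x$. Suppose that it fails for general $x$. Then $h^0(T_H)\le p+\dim\mathfrak{aut}(\hat Y)$, and Theorem 1.4 gives
$$h^0(T_X)\le N+p+2+\dim\mathfrak{aut}(\hat Y).$$
Use the first bound of Lemma 3.2 for $Gr(n,2n)$, and the second in the other cases.

| $S$ | bound for $\dim\mathfrak{aut}(\hat Y)$ | bound for $h^0(T_X)$ | $\dim\operatorname{Aut}S$ |
|---|---|---|---|
| $Gr(n,2n)$ | $2(n-1)^2$ | $3n^2-2n+2$ | $4n^2-1$ |
| $\mathbb S_n$ | $n^2-3n+3$ | $3N+1$ | $4N+n$ |
| $E_6/P_1$ | $34$ | $62$ | $78$ |
| $E_7/P_7$ | $81$ | $126$ | $133$ |

Each row contradicts Proposition 2.1. ∎

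### 3.3. Identification of the second VMRT

Let $E,Q$ be vector spaces of dimensions $k\ge2$ and $q\ge0$. Denote by $Z_{k,q}\subset\mathbb P(\operatorname{Sym}^2E\oplus(E\otimes Q))$ the closure of the set of points $[v^2+v\otimes w]$. It has dimension $k+q-1$. It is a Veronese variety for $q=0$, and the VMRT of a symplectic Grassmannian otherwise.

**Theorem 3.4** ([FH12], [FH18, Theorem 7.13]; see also [Li23, §3.2]). *An irreducible smooth nondegenerate variety $Y\subsetneq\mathbb PV$ with nonzero prolongation is one of the following.*

1. *A quadric, a Segre variety $\mathbb P^{a-1}\times\mathbb P^{b-1}$, a Grassmannian $Gr(2,s)$ with $s\geq5$, some $Z_{k,q}$, $\mathbb S_5$, or $E_6/P_1$.*
2. *A linear section of $Gr(2,5)$ of codimension at most $2$, or of $\mathbb S_5$ of codimension at most $3$.*
3. *A biregular projection of a Segre variety, of $Gr(2,s)$ or of $Z_{k,q}$. Its nonzero centre lies in the span $V'$ of a standard subvariety $\mathbb P^{a-2}\times\mathbb P^{b-2}$, $Gr(2,s-2)$ or $Z_{k-1,q}$, respectively.*

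The condition on the centre follows from [FH12, Propositions 4.10–4.12 and 4.18].

**Lemma 3.5.** *In our situation, $Y$ is one of the following.*

- *For $S=Gr(n,2n)$: $v_2(\mathbb P^2)$ with $n=4$, or $\mathbb P^2\times\mathbb P^3$ with $n=7$.*
- *For $S=\mathbb S_n$: $\mathbb P^1\times\mathbb P^{n-3}$, or a codimension two section of $Gr(2,5)$ with $n=6$.*
- *For $S=E_6/P_1$: $Gr(2,5)$.*
- *For $S=E_7/P_7$: $\mathbb S_5$.*

*Proof.* In case (3), the subspace $V'$ has codimension $m+1$ before projecting. The centre avoids the secant variety of the standard subvariety. In particular this secant variety does not fill $\mathbb PV'$, which forces $m\ge6$, $m\ge12$ and $m\ge3$ in the three respective cases. Its cone has dimension $2m-4$, $2m-10$ and $2m-1$, respectively. Hence $p$ is at least $3m-3$, $3m-9$ and $3m$. In every case $p\ge2m+3$, contrary to (3.2).

Quadrics are excluded by $p-m\ge3$. For the other three series, $p-2m$ equals
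$$(a-2)(b-2),\qquad\tfrac12(s^2-9s+16),\qquad1+\tfrac12(k-1)(k-2)+(k-2)q .$$
The remaining varieties have $(m,p)$ equal to $(16,27)$, $(5,9)$, $(4,8)$, or $(10-j,16-j)$ with $0\le j\le3$. Comparison with (3.2) gives the list. ∎

**Lemma 3.6.** *The codimension two section of $Gr(2,5)$ does not occur.*

*Proof.* In this case $N=15$ and $p=8$. The fourfold $Y\subset\mathbb P^7$ lies on exactly five independent quadrics, and its secant variety is $\mathbb P^7$.

A section of $u$ vanishing to order at least two at $z$ vanishes on the lines through $z$. So its quadratic term vanishes on $Y$. By Cartan's theorem (see [Li23, Theorem 2.6]), the leading terms of sections at a general point are closed under differentiation. A section vanishing to order at least three would thus produce a nonzero cubic singular along $Y$. Such a cubic vanishes on the secant variety, which is impossible. Hence no nonzero section vanishes to order at least three at $z$, and
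$$h^0(H,u)\le1+8+5=14 .$$

Let $\omega$ be a skew form on $W_x$ vanishing on the tangent lines of $\mathcal C_x$. For a local parametrization $\alpha$ of $\hat{\mathcal C}_x$, differentiate $\omega(\alpha,\partial_j\alpha)=0$ and take the symmetric part. This gives $\omega(\alpha,\partial_j\partial_k\alpha)=0$. So the section $\omega(\alpha,\cdot)$ of $u$ vanishes to order at least three at the general point $[\alpha]$. It is therefore zero, and $\omega=0$.

By (F2), $W_x=T_xX$. Then $15=\dim W_x\le h^0(H,u)\le14$, which is absurd. ∎

## 4. Proof of main result

*Proof of Theorem 1.2(1).* By Proposition 2.1, we may assume that $X$ is Fano with $-K_X=iL$ and $\operatorname{ch}_2(T_X)=\frac\delta2L^2$. It is covered by lines by Corollary 2.3. By Theorem 1.3 and Lemma 2.4, $H_x$ is an irreducible Fano manifold of dimension $p$ with $-K_{H_x}=ru$.

We recall Wiśniewski's theorem [Wi90]: a Fano $p$-fold of Picard number at least two has index at most $p/2+1$, with equality only for $\mathbb P^{p/2}\times\mathbb P^{p/2}$. So if $H_x$ has Picard number at least two, then $S=Gr(n,2n)$ and
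$$(H_x,u)\cong(\mathbb P^{n-1}\times\mathbb P^{n-1},\mathcal O(1,1)).$$
Lemma 2.6 then gives $X\cong S$.

Otherwise Section 3 applies. By Lemmas 3.5 and 3.6, the VMRT of $H_x$ is that of an IHSS, so Mok's theorem identifies $H_x$.

- If $S$ is $\mathbb S_n$, $E_6/P_1$ or $E_7/P_7$, then $H_x$ is $Gr(2,n)$, $\mathbb S_5$ or $E_6/P_1$, respectively, and $u$ is the ample generator. Lemma 2.6 gives $X\cong S$.
- If $S=Gr(n,2n)$, then either $n=4$ and $H_x\cong Lag(3,6)$, or $n=7$ and $H_x\cong Gr(3,7)$. These are the VMRTs of $F_4/P_1$ and $E_7/P_2$, which have dimensions $15$ and $42$. Lemma 2.6 would give $16\le15$ or $49\le42$. So this case does not occur. ∎

*Proof of Theorem 1.2(2).* Since $X$ is uniruled, $K_X$ is not ample. By Proposition 2.1, Theorem 1.3 and Lemma 2.4, $H_x$ is an irreducible Fano manifold of dimension $n-1$ with $-K_{H_x}\equiv\frac n2u$.

In the integral cohomology of $Lag(n,2n)$ we have $h^2=2c_2$, where $c_2$ is the second Chern class of the tautological bundle. So $\theta=\pi_*(L^2)$ is divisible by two. Its restriction to $H_x$ is $u$. Hence $u=2v$ for an ample line bundle $v$, and $-K_{H_x}=nv$.

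A Fano manifold whose index exceeds its dimension is a projective space, by the Kobayashi–Ochiai theorem. Thus $(H_x,u)\cong(\mathbb P^{n-1},\mathcal O(2))$, and Lemma 2.6 gives $X\cong Lag(n,2n)$. ∎

**Remark 4.1.** The homeomorphism was used only through an isomorphism of integral cohomology rings preserving $w_2$ and the rational Pontryagin classes. Theorem 1.2 holds under this weaker assumption.
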